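\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\W}{\wedge}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\psim}{\widehat\psi}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title{Existence of compact symplectic half-flat 6-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C15, 53D05, 53C25}
\keywords{Symplectic half-flat, Type IIA structure, crepant resolution, conifold transition}

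\begin{document}

\begin{abstract}
We prove that a compact symplectic 6-manifold is symplectic half-flat as soon as it carries a closed positive primitive 3-form, that is, a Type IIA structure. In fact, the norm of such a form can be lowered to any prescribed positive function within its cohomology class. We deduce that symplectic half-flat structures exist on crepant resolutions of Type IIA orbifolds, and on symplectic conifold transitions of Calabi--Yau threefolds along special Lagrangian spheres of a common phase. As a consequence, every finitely presented group is the fundamental group of a compact symplectic half-flat 6-manifold, and there are infinitely many simply connected examples with $b_3=0$.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the existence of symplectic half-flat structures on compact manifolds, with no assumption of symmetry.

An $\SU(3)$-structure on a 6-manifold is described by a non-degenerate 2-form $\omega$ and a 3-form $\psi$, which is the real part of a complex volume form $\psi+i\psim$ of constant length \cite{Hit}. It is \emph{symplectic half-flat} (SHF) if $d\omega=0$ and $d\psi=0$. The further equation $d\psim=0$ would make it Calabi--Yau. Thus, SHF structures are a natural substitute for Calabi--Yau structures on symplectic manifolds with $c_1=0$, and they were studied from this point of view by de Bartolomeis and Tomassini \cite{DeBTom}.

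If the length of $\psi$ is allowed to vary, one obtains the \emph{Type IIA structures} of Fei, Phong, Picard and Zhang \cite{FPPZ}. These form an open set in the vector space of closed primitive 3-forms. A SHF structure solves, in addition, a fully nonlinear equation of Monge--Amp\`ere type.

Few compact SHF manifolds are known besides Calabi--Yau threefolds. The examples in the literature are nilmanifolds and solvmanifolds \cite{ConTom,FMOU,TomVez}, and twistor spaces of self-dual Einstein 4-manifolds of negative scalar curvature \cite{Xu}. Podest\`a and Raffero \cite{PoRa} showed that compact homogeneous examples are flat, and that the only noncompact ones with a transitive semisimple group are the twistor spaces of the real hyperbolic 4-space and of the complex hyperbolic plane. To our knowledge, no compact simply connected SHF manifold was known other than those diffeomorphic to Calabi--Yau threefolds.

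Symplectic 6-manifolds with $c_1=0$ are much more abundant. Smith, Thomas and Yau \cite{STY} constructed many by conifold transitions. Fine and Panov \cite{FP1,FP2} resolved twistor spaces of hyperbolic orbifolds, obtaining simply connected examples with $b_3=0$ and, by a theorem of Panov and Petrunin \cite{PaPe}, examples with any finitely presented fundamental group. These constructions produce only the symplectic form. On the mirror side, Fu, Li and Yau \cite{FLY} proved that complex conifold transitions carry balanced metrics.

Here we show that this diversity persists for SHF manifolds. The main analytic result is Theorem \ref{normThm}: on a compact manifold, the norm of a Type IIA structure can be replaced by any smaller positive function, keeping $\omega$ and $[\psi]$ fixed. In particular, \emph{every compact Type IIA manifold is SHF}, for the same symplectic form (Corollary \ref{IIAisSHF}). The existence problem is thereby reduced to an open condition, which is suited to gluing. We use this to put SHF structures on crepant resolutions of all compact Type IIA orbifolds (Theorem \ref{resThm}), and on conifold transitions along Lagrangian spheres on which $\psi$ vanishes, when $b_1=0$ (Theorem \ref{coniThm}). Finally, starting from the homogeneous space $\SO(4,1)/\mathrm U(2)$ of \cite{PoRa} and the orbifolds of \cite{FP2,PaPe}, we prove in Theorem \ref{mainThm} that \emph{every finitely presented group is the fundamental group of a compact SHF 6-manifold}, and that \emph{there are compact simply connected SHF 6-manifolds with $b_3=0$ and $b_2$ arbitrarily large}. We do not decide whether every compact symplectic 6-manifold with $c_1=0$ is SHF.

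The proof of Theorem \ref{normThm} combines oscillations in the manner of Nash \cite{Nash} with a scalar elliptic equation at a larger scale. Finitely many steps give a smooth exact solution. The mirror problem is the form-type Calabi--Yau equation of Fu, Wang and Wu \cite{FWW}, who solved it with smaller constant volume on flat tori. An equation for deformations of the holomorphic volume form of a K\"ahler manifold was considered in \cite{Ego}.

\begin{notation}
Manifolds are connected and have no boundary, orbifolds are effective, and cohomology has real coefficients. We often omit the wedge sign between 1-forms.
\end{notation}

\section{Preliminaries}
\subsection{Positive 3-forms in six dimensions}
Let $(V,\omega)$ be a six-dimensional symplectic vector space. A 3-form $\psi$ is \emph{primitive} if $\omega\W\psi=0$. We call it \emph{positive} if there are linear coordinates $z_j=x_j+iy_j$ and a number $\varrho>0$ such that
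\[
\omega=\sum_{j=1}^3dx_j\W dy_j,\qquad \psi=\varrho\,\re(dz_1dz_2dz_3).
\]
Such a coframe is said to be \emph{adapted}. Positive forms are a single orbit of $\mathrm{Sp}(6,\R)\times\R^+$, with stabilizer $\SU(3)$, and this orbit is open in the 14-dimensional space of primitive forms \cite{Hit}. Hence, the complex structure $J$, the metric $g$, the form $\psim=\varrho\im(dz_1dz_2dz_3)$ and the \emph{norm} $\varrho=\varrho(\psi)$ are smooth functions of $\psi$. They satisfy $\psi\W\psim=\frac23\varrho^2\omega^3$.

By rescaling $(x_j,y_j)\mapsto(\lambda_jx_j,\lambda_j^{-1}y_j)$, we see that for $a_0,\ldots,a_3>0$ the form
\begin{equation}\label{diag}
a_0\,dx_1dx_2dx_3-a_1\,dx_1dy_2dy_3-a_2\,dy_1dx_2dy_3-a_3\,dy_1dy_2dx_3
\end{equation}
is positive, with $\varrho^4=a_0a_1a_2a_3$.

\begin{definition}
A \emph{Type IIA structure} on a 6-manifold or orbifold is a pair $(\omega,\psi)$, where $\omega$ is symplectic and $\psi$ is a closed 3-form which is positive at each point. It is \emph{SHF} if $\varrho(\psi)\equiv1$.
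\end{definition}

For instance, any K\"ahler form and the real part of any holomorphic volume form define a Type IIA structure.

\subsection{Closed primitive 3-forms}
Let $(M,\omega)$ be a symplectic 6-manifold. The map $L=\omega\W\cdot:\Lambda^2\to\Lambda^4$ is invertible, and we put
\[
D=d\,L^{-1}d:\Omega^3(M)\to\Omega^3(M).
\]
On primitive forms, this is the middle operator of the complex studied in \cite{TsYau}. For every $\beta$, the form $D\beta$ is exact. It is also primitive, as $\omega\W D\beta=dd\beta=0$. The principal symbol of $D$ is $s(\xi)\beta=\xi\W L^{-1}(\xi\W\beta)$.

Suppose that $\kappa$ is a 2-form in the variables $x_2,y_2,x_3,y_3$ with $\kappa\W(dx_2dy_2+dx_3dy_3)=0$. Then $dx_1dy_1\W\kappa=L\kappa$, whence
\begin{equation}\label{symbol}
s(dx_1)(dy_1\W\kappa)=dx_1\W\kappa,\qquad s(dy_1)(dx_1\W\kappa)=-dy_1\W\kappa.
\end{equation}

Given a positive form $\psi_0$ of norm one, and a small primitive form $\eta$, write
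\begin{equation}\label{taylor}
G(\eta):=\log\varrho(\psi_0+\eta)=\ell(\eta)+Q(\eta)+R(\eta),
\end{equation}
where $\ell$ is linear, $Q$ is quadratic and $R$ vanishes to third order. In an adapted coframe, $G$ is one fixed smooth function.

\begin{lemma}\label{algebra}
Let $\xi\neq0$ be a covector, and choose a coframe adapted to $\psi_0$ with $dx_1=\xi/|\xi|$. Then:
\begin{enumerate}[1)]
\item $\ell\big(2s(\xi)\psim_0\big)=|\xi|^2$;
\item if $b=2|\xi|^{-2}dy_1\W(dx_2dx_3+dy_2dy_3)$ and $\eta=s(\xi)b$, then $\ell(\eta)=0$ and $Q(\eta)=-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\psim_0=dx_1\W(dx_2dy_3+dy_2dx_3)+dy_1\W(dx_2dx_3-dy_2dy_3)$. By \eqref{symbol}, $s(dx_1)\psim_0=dx_1\W(dx_2dx_3-dy_2dy_3)$ and $\eta=2dx_1\W(dx_2dx_3+dy_2dy_3)$. Then \eqref{diag} gives $G(t\,s(dx_1)\psim_0)=\frac12\log(1+t)$ and $G(t\eta)=\frac14\log(1-4t^2)$.
\end{proof}

The next lemma will be used for gluing. Throughout, $\chi:\R\to[0,1]$ is a smooth function equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$.

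\begin{lemma}\label{cutoff}
Let $(M,\omega,\psi)$ be a Type IIA manifold and $S\subset M$ a compact submanifold. Let $\psi_1$ be a closed primitive 3-form defined near $S$, with $(\psi_1)_x=\psi_x$ in $\Lambda^3T_x^*M$ for all $x\in S$. Then there is $\beta'$, supported arbitrarily near $S$, such that $\psi+D\beta'$ is positive on $M$ and equals $\psi_1$ near $S$.
\end{lemma}
\begin{proof}
Let $r$ be the distance from $S$, and $H$ the radial homotopy operator of a tubular neighbourhood. It raises the order of vanishing along $S$ by one. The form $\gamma=H(\psi_1-\psi)$ is $O(r^2)$ and satisfies $d\gamma=\psi_1-\psi$. So $\omega\W\gamma$ is closed, and $\beta=H(\omega\W\gamma)$ is $O(r^3)$ with $d\beta=L\gamma$. Thus $D\beta=\psi_1-\psi$. Since $D$ has order two, $D(\chi(r/t)\beta)=O(t)$, and we take $\beta'=\chi(r/t)\beta$ with $t$ small.
\end{proof}

\begin{remark}\label{cutoffRem}
The construction is equivariant, so it applies to strata of orbifolds. Moreover, $\beta$ vanishes over every open subset of $S$ over which $\psi_1=\psi$ in the whole tube. Hence $S$ need not be compact, provided that $\psi_1=\psi$ over the complement of a compact subset of $S$.
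\end{remark}

\section{Type IIA structures with prescribed norm}
In this section, we prove the following.

\begin{theorem}\label{normThm}
Let $(M,\omega,\psi)$ be a compact Type IIA manifold, and let $f$ be a smooth function with $0<f<\varrho(\psi)$. Then there is a smooth 3-form $\beta$ such that $\psi+D\beta$ is positive and $\varrho(\psi+D\beta)=f$.
\end{theorem}

Taking for $f$ a small constant and dividing the resulting form by it, we get:

\begin{corollary}\label{IIAisSHF}
Every compact Type IIA manifold $(M,\omega,\psi)$ has a SHF structure $(\omega,\psi')$ with $[\psi']$ a positive multiple of $[\psi]$.
\end{corollary}

We lower the norm in small steps. The point of the next proposition is that the size of a step does not depend on the Type IIA structure.

\begin{proposition}\label{step}
For every $K\geq1$ there is $a_0(K)>0$ with the following property. Let $(M,\omega,\psi)$ be a compact Type IIA manifold, $m:M\to[1,K]$ a smooth function, and $0<a\leq a_0(K)$. Then there is a smooth $\beta$ such that $\psi+D\beta$ is positive and $\varrho(\psi+D\beta)=e^{-a^2m}\varrho(\psi)$.
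\end{proposition}

\begin{proof}[Proof of Theorem \ref{normThm}]
Put $p=\log(\varrho(\psi)/f)>0$, $m=p/\min p$ and $K=\max m$. Choose an integer $k$ so large that $a=(\min p/k)^{1/2}\leq a_0(K)$, and apply Proposition \ref{step} $k$ times.
\end{proof}

The rest of the section contains the proof of Proposition \ref{step}. Write $\varrho=\varrho(\psi)$, $\psi_0=\varrho^{-1}\psi$, and $D'\beta=\varrho^{-1}D(\varrho\beta)$. The operator $D'$ takes primitive values and has the same principal symbol as $D$. With $G$ as in \eqref{taylor}, it suffices to solve
\begin{equation}\label{goal}
G(D'\beta)=-a^2m.
\end{equation}

\subsection{Scales and norms}
Fix a connection $\nabla$ preserving the $\SU(3)$-structure $(\omega,\psi_0)$, and let $g$ be the associated metric. The symbol $s$ and the function $G$ are invariant under parallel transport. Set $\alpha=\frac14$. For a tensor field $T$ and a scale $t>0$, let
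\[
\|T\|_{k,t}=\sum_{i=0}^kt^i\sup|\nabla^iT|+t^{k+\alpha}[\nabla^kT]_\alpha,
\]
the H\"older seminorm being defined by parallel transport along short geodesics. We use two scales,
\[
\delta\qquad\text{and}\qquad\e=a^2\delta,
\]
where $a\leq1$. For a tensor field $T$ and a function $v$, we have
\begin{equation}\label{scales}
\|T\|_{0,\e}\leq\|T\|_{0,\delta}\leq a^{-1/2}\|T\|_{0,\e},\qquad \|\e\,dv\|_{1,\e}\leq a^2\|v\|_{2,\delta}.
\end{equation}

The order of the choices is as follows. \emph{The letter $C$ denotes constants depending only on $K$. Each estimate holds for $\delta\leq\delta_0$, where $\delta_0$ may depend on $(M,\omega,\psi)$, on $m$, on $a$ and on the auxiliary choices below.} Likewise, $o(1)$ refers to $\delta\to0$ with all these data fixed. For example, a fixed smooth tensor field satisfies $\|T\|_{k,\delta}=\sup|T|+o(1)$.

Let $\Delta=\mathrm{div}\,\mathrm{grad}$. The operator $1-\delta^2\Delta:C^{2,\alpha}\to C^{0,\alpha}$ is invertible, and
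\begin{equation}\label{schauder}
\|w\|_{2,\delta}\leq C\|(1-\delta^2\Delta)w\|_{0,\delta}.
\end{equation}
Indeed, the maximum principle gives $\sup|w|\leq\sup|(1-\delta^2\Delta)w|$. One then applies the interior Schauder estimate \cite[Ch.~6]{GT} on unit balls of the metric $\delta^{-2}g$, which become uniformly Euclidean as $\delta\to0$.

Finally, by the Leibniz rule, $D'(vb)-vD'b$ is the sum of universal bilinear expressions in $(\nabla^2v,b)$ and $(dv,\nabla b)$, and of a fixed tensor applied to $(dv,b)$. Thus, for every function $v$ and 3-form $b$,
\begin{equation}\label{leibniz}
\|\e^2D'(vb)-v\,\e^2D'b\|_{0,\e}\leq C\|\e\,dv\|_{1,\e}\|b\|_{1,\e}\leq Ca^2\|v\|_{2,\delta}\|b\|_{1,\e}.
\end{equation}

\subsection{Oscillating forms}
Near each point of $M$ there are a function $\theta$ with $1<|d\theta|<2$ and an adapted coframe field whose first element is $d\theta/|d\theta|$. Take a triangulation so fine that each closed star lies in such a neighbourhood. For $j=0,\ldots,6$, let $U_j$ be the union of the open stars, in the barycentric subdivision, of the barycentres of the $j$-simplices. This union is disjoint, and the sets $U_j$ cover $M$. We therefore have functions $\theta_j$ on $U_j$ with
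\[
4^j<|d\theta_j|<2\cdot4^j.
\]
Let $b_j$ and $\eta_j=s(d\theta_j)b_j$ be the smooth forms on $U_j$ given by Lemma \ref{algebra}. They are bounded by universal constants. Choose $\chi_j\in C_c^\infty(U_j)$ with $\sum\chi_j^2=1$, and put
\[
b=-\sqrt2\sum_j\chi_j\cos(\theta_j/\e)\,b_j,\qquad Y=\sqrt2\sum_j\chi_j\cos(\theta_j/\e)\,\eta_j.
\]
In $\e^2D'b$, only the terms in which both derivatives fall on the cosine survive as $\e\to0$. Hence
\begin{equation}\label{waves}
\|b\|_{2,\e}+\|Y\|_{0,\e}\leq C,\qquad\|\e^2D'b-Y\|_{0,\e}=o(1),\qquad\ell(Y)=0.
\end{equation}

Since $Q(\eta_j)=-1$, expanding the products of cosines gives
\[
Q(Y)=-1+\sum_kq_k\cos(\vartheta_k/\e).
\]
Here $\vartheta_k$ runs over the functions $2\theta_j$ and $\theta_i\pm\theta_j$ with $i>j$. The coefficients $q_k$ are smooth, independent of $\e$, bounded by $C$, and compactly supported in the domain of $\vartheta_k$. By the choice of the $\theta_j$, we have $2\leq|d\vartheta_k|\leq4^7$. So we may define
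\[
h=\sum_kq_k|d\vartheta_k|^{-2}\cos(\vartheta_k/\e).
\]
By the first part of Lemma \ref{algebra},
\begin{equation}\label{corrector}
\|h\|_{2,\e}\leq C,\qquad\big\|\ell\big(\e^2D'(2h\psim_0)\big)+1+Q(Y)\big\|_{0,\e}=o(1).
\end{equation}

\subsection{The scalar equation}
Let $\mathcal B=\{w\in C^{2,\alpha}(M):\|w\|_{2,\delta}\leq\frac12\}$. For $w\in\mathcal B$ we set
\begin{equation}\label{ansatz}
\beta(w)=a\e^2\sqrt{m+w}\;b+2a^2\e^2(m+w)\,h\,\psim_0+2a^2\delta^2\,w\,\psim_0.
\end{equation}
The first term lowers $\log\varrho$ by $a^2(m+w)$ on average. The second cancels the oscillating part of this change, and the third makes the equation for $w$ elliptic.

We say that an expression $T(w)$ is $\mathcal O(t)$ if, for all $w,w'\in\mathcal B$,
\[
\|T(w)\|_{0,\e}\leq Ct,\qquad\|T(w)-T(w')\|_{0,\e}\leq Ct\,\|w-w'\|_{2,\delta}.
\]
Note that $\mathcal O(t)\mathcal O(t')=\mathcal O(tt')$. We take $\delta$ so small that all terms $o(1)$ are at most $a^2$.

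As $\frac12\leq m+w\leq K+\frac12$, the maps $w\mapsto m+w$ and $w\mapsto\sqrt{m+w}$ are bounded and Lipschitz on $\mathcal B$ for the norm $\|\cdot\|_{2,\delta}$, with constants $C$. So \eqref{leibniz}, \eqref{waves} and \eqref{corrector} give
\begin{align*}
\e^2D'\big(\sqrt{m+w}\;b\big)&=\sqrt{m+w}\;Y+\mathcal O(a^2),\\
\e^2D'\big(2(m+w)h\psim_0\big)&=(m+w)\,\e^2D'(2h\psim_0)+\mathcal O(a^2).
\end{align*}
The lower order terms of $\delta^2D'(2w\psim_0)$ are bounded by $o(1)\|w\|_{2,\delta}$. This expression is therefore $\mathcal O(1)$, and Lemma \ref{algebra} shows that
\[
\ell\big(\delta^2D'(2w\psim_0)\big)=\delta^2\Delta w+\mathcal O(a^2).
\]
Adding up and using \eqref{corrector}, we obtain $D'\beta(w)=a\sqrt{m+w}\;Y+a^2Z(w)$, where
\[
Z(w)=\mathcal O(1),\qquad\ell(Z(w))=\delta^2\Delta w-(m+w)\big(1+Q(Y)\big)+\mathcal O(a).
\]

In particular, $D'\beta(w)=\mathcal O(a)$. Thus, if $a$ is small in terms of $K$, the form $\psi_0+D'\beta(w)$ is positive. Also $R(D'\beta(w))=\mathcal O(a^3)$, because $R$ is a fixed smooth function vanishing to third order. Recalling that $\ell(Y)=0$, we find
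\begin{align*}
a^{-2}G(D'\beta(w))&=\ell(Z(w))+(m+w)Q(Y)+\mathcal O(a)\\
&=\delta^2\Delta w-m-w+E(w),\qquad\text{with }E(w)=\mathcal O(a).
\end{align*}
Equation \eqref{goal} for $\beta(w)$ is thus equivalent to
\[
w=(1-\delta^2\Delta)^{-1}E(w).
\]
By \eqref{scales} and \eqref{schauder}, the right-hand side has norm and Lipschitz constant at most $Ca^{1/2}$ with respect to $\|\cdot\|_{2,\delta}$. If $Ca^{1/2}\leq\frac12$, it is a contraction of $\mathcal B$, and we get a solution $w\in C^{2,\alpha}$.

It remains to check that $w$ is smooth. Since $\beta(w)$ depends pointwise on $w$, the equation $a^{-2}G(D'\beta(w))=-m$ is a scalar equation of second order with smooth coefficients. From \eqref{ansatz} and $\e=a^2\delta$,
\[
\frac{\partial\beta}{\partial w}=a^2\delta^2\Big(2\psim_0+2a^4h\psim_0+\frac{a^3b}{2\sqrt{m+w}}\Big).
\]
The differential of $G$ at $D'\beta(w)$ differs from $\ell$ by at most $Ca$. So the principal symbol of the linearization at $w$ is at least $(1-Ca)\delta^2|\xi|^2$. For $Ca<1$ the equation is elliptic at $w$, and $w$ is smooth \cite[Lemma 17.16]{GT}. All the restrictions imposed on $a$ depend only on $K$. This proves Proposition \ref{step}. \qed

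\section{Resolutions and conifold transitions}
By Corollary \ref{IIAisSHF}, a compact manifold is SHF once we have covered it with matching Type IIA structures. In both constructions of this section, the piece to be glued in is K\"ahler and has a holomorphic volume form. It need not be Ricci-flat.

\subsection{Crepant resolutions}
Let $(X,\omega,\psi)$ be a compact Type IIA orbifold. Its isotropy groups are finite subgroups of $\SU(3)$, and a non-trivial element of $\SU(3)$ fixes at most a complex line. So the singular set $S$ is the union of a finite set $P$, where the isotropy fixes no non-zero vector, and of a $J$-holomorphic curve $\Sigma=S\smallsetminus P$. Along $\Sigma$ the local model is $\C\times\C^2/\Gamma$, with $\Gamma\subset\SU(2)$.

For a finite group $\Gamma\subset\mathrm{SL}(3,\C)$, let $\Gamma\text{-Hilb}(\C^3)$ be the space of $\Gamma$-invariant finite subschemes of $\C^3$ whose ring of functions is the regular representation. By \cite{BKR}, it is a projective crepant resolution of $\C^3/\Gamma$.

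\begin{theorem}\label{resThm}
Let $(X,\omega,\psi)$ be a compact Type IIA orbifold. Then there are a compact SHF manifold $(\widetilde X,\widetilde\omega,\widetilde\psi)$ and a continuous map $\pi:\widetilde X\to X$ which is a diffeomorphism over $X\smallsetminus S$ and is modelled on $\Gamma\text{-}\mathrm{Hilb}(\C^3)\to\C^3/\Gamma$ near each point of $S$. Moreover, $[\widetilde\psi]$ is a positive multiple of $\pi^*[\psi]$.
\end{theorem}

We begin by making the structure integrable near the singularities.

\begin{lemma}\label{integrable}
After adding an exact form to $\psi$, we may assume that on a neighbourhood $U$ of $S$ the almost complex structure is integrable and $\Omega=\psi+i\psim$ is holomorphic.
\end{lemma}
\begin{proof}
Take an equivariant Darboux chart at each $p\in P$. Applying Lemma \ref{cutoff} to the constant form $\psi_p$, we may assume that $\omega$ and $\Omega$ have constant coefficients on a ball around $p$.

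Let $q:N\to\Sigma$ be the normal orbibundle. Locally, it is a Hermitian bundle of rank two with a fibrewise action of $\Gamma$. The values of $\Omega$ along $\Sigma$ define a nowhere vanishing section of $K_\Sigma\otimes\Lambda^2N^*$. Consider the $\Gamma$-invariant $\bar\partial$-operators on $N$ for which this section is holomorphic. They exist locally, since any invariant $\bar\partial$-operator can be corrected by a scalar $(0,1)$-form, and they can be patched by a partition of unity. Choose one which is the standard operator in smaller balls around $P$. It is integrable because $\Sigma$ is a curve.

The total space of $N$ is now a complex orbifold with canonical bundle $q^*(K_\Sigma\otimes\Lambda^2N^*)$, so our section gives a holomorphic volume form $\Omega'$. The closed $(1,1)$-form
\[
\omega'=q^*(\omega|_\Sigma)+\tfrac i2\partial\bar\partial|v|^2,\qquad v\in N,
\]
is K\"ahler near the zero section. Transport $(\omega',\Omega')$ to $X$ by the normal exponential map. It agrees with $(\omega,\Omega)$ at each point of $\Sigma$, and in the whole tube near $P$. Extending it by $(\omega,\Omega)$ on small balls around $P$, we obtain a K\"ahler structure with a holomorphic volume form on a neighbourhood of $S$.

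The radial homotopy operator gives $\omega'-\omega=d\lambda$, where $\lambda$ vanishes to second order along $\Sigma$ and identically near $P$. Moser's argument then provides a diffeomorphism $\Phi$ between neighbourhoods of $S$ with $\Phi^*\omega'=\omega$. It is the identity near $P$, and it has the 1-jet of the identity along $\Sigma$. We conclude by applying Lemma \ref{cutoff} and Remark \ref{cutoffRem} to $\psi_1=\re\Phi^*\Omega'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{resThm}]
Let $U$ and $\Omega$ be as in Lemma \ref{integrable}.

\smallskip\noindent{\bf 1) The resolution.}
Holomorphic charts of $U$ can be linearized, and $\Gamma$-Hilb is natural under equivariant biholomorphisms. Near an orbit with stabilizer $\Gamma'\subset\Gamma$, induction identifies $\Gamma'$-Hilb with $\Gamma$-Hilb. So the local resolutions patch to a crepant resolution $\pi:\widetilde U\to U$, and $\pi^*\Omega$ extends to a holomorphic volume form $\widetilde\Omega$. Let $\widetilde X$ be the union of $\widetilde U$ and $X\smallsetminus S$.

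In a chart, let $\mathcal R$ be the tautological bundle of algebras on $\Gamma$-Hilb, of rank $|\Gamma|$. The line bundle $\det\mathcal R$ is $\pi$-ample, by the Pl\"ucker embedding. The discriminant of the trace form is a section of $(\det\mathcal R)^{-2}$ which does not vanish at free orbits. Let $E$ be its divisor, divided by $|\Gamma|$. Under induction, $\mathcal R_\Gamma$ is a product of $[\Gamma:\Gamma']$ copies of $\mathcal R_{\Gamma'}$. Hence $E$ is a globally defined $\mathbb Q$-divisor supported in $\pi^{-1}(S)$, and $-E$ is $\pi$-ample.

\smallskip\noindent{\bf 2) The symplectic form.}
Choose $k>0$ with $kE$ integral. Locally, invariant polynomials embed $U$ in some $\C^n$. Over each small open set of $U$, the bundle $\mathcal O_{\widetilde U}(-kE)$ has a metric of positive curvature, and over $U\smallsetminus S$ it has a flat metric. Patch these metrics by a partition of unity on $U$ whose members are locally restrictions of smooth functions on $\C^n$. The resulting curvature form $\Theta$ has compact support. It is positive on $\ker d\pi$, where $\pi$ is regarded as a map to $\C^n$, since the terms with derivatives of the partition vanish there.

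The current $\pi^*\omega$ has continuous local potentials and is smooth off $\pi^{-1}(S)$. Locally, it dominates a positive multiple of $\pi^*\omega_{\C^n}$. Therefore, for small $t>0$, the current $T=\pi^*\omega+t\Theta$ dominates a Hermitian form $\gamma$ on $\widetilde U$.

Write $T=T_0+i\partial\bar\partial u$, with $T_0$ smooth and $u$ continuous and smooth off $\pi^{-1}(S)$. Let $\phi$ be a smooth function equal to $1$ near $\pi^{-1}(S)$ and to $-1$ outside a compact set. Take $c>0$ with $c\,i\partial\bar\partial\phi>-\gamma/2$. Richberg's theorem (\cite{Ric}, \cite[Ch.~I, \S5.E]{Dem}) gives a smooth $u'$ with $|u'-u|<c/2$ and $T_0+i\partial\bar\partial u'\geq\gamma/2$. Replacing $u$ by a regularized maximum of $u$ and $u'+c\phi$, we obtain a smooth K\"ahler form $\widetilde\omega$ on $\widetilde U$, equal to $\omega$ outside a compact set.

The pair $(\widetilde\omega,\re\widetilde\Omega)$ extends by $(\omega,\psi)$ to a Type IIA structure $(\widetilde\omega,\psi_1)$ on $\widetilde X$.

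\smallskip\noindent{\bf 3) The cohomology class.}
Let $\mathcal A^\bullet$ be the complex of sheaves of real orbifold forms on $X$ whose germs at points of $S$ are real parts of holomorphic forms. By the smooth and holomorphic Poincar\'e lemmas, it resolves the constant sheaf $\R$. It is a subcomplex of the orbifold de Rham complex. It also pulls back to the de Rham complex of $\widetilde X$, as invariant holomorphic forms extend to any resolution of a quotient singularity \cite[Lemma 1.11]{Ste}. Since $\psi$ is a closed global section of $\mathcal A^3$, we get $[\psi_1]=\pi^*[\psi]$. Corollary \ref{IIAisSHF} completes the proof.
\end{proof}

\subsection{Conifold transitions}
Let $\mathcal Q=\{\sum z_j^2=0\}\subset\C^4$. The complement of the zero section in $T^*S^3$ is symplectomorphic to $\mathcal Q\smallsetminus\{0\}$. Thus, collapsing a Lagrangian 3-sphere produces a node. A \emph{conifold transition} replaces each such node by one of its two small resolutions. By \cite{STY}, if disjoint Lagrangian spheres satisfy a relation
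\begin{equation}\label{good}
\sum_{i=1}^n c_i[L_i]=0\quad\text{in }H_3(M;\R),\qquad c_i\neq0\text{ for all }i,
\end{equation}
then one of the $2^n$ transitions $\widehat M$ has a class in $H^2(\widehat M)$ which is positive on all exceptional curves, and $\widehat M$ is symplectic.

\begin{theorem}\label{coniThm}
Let $(M,\omega,\psi)$ be a compact Type IIA manifold with $b_1(M)=0$. Let $L_1,\ldots,L_n$ be disjoint Lagrangian 3-spheres satisfying \eqref{good}, to which $\psi$ pulls back to zero. Then $\widehat M$ admits a SHF structure.
\end{theorem}

The hypothesis on $\psi$ holds for special Lagrangian spheres of a common phase in a Calabi--Yau threefold.

\begin{proof}
{\bf 1) The model.}
Write a non-zero point of $T^*S^3$ as $(q,rp)$, where $r>0$ and $(q,p,v_2,v_3)$ is a positive orthonormal frame of $\R^4$. Put $e^1=\langle p,dq\rangle$, and $e^i=\langle v_i,dq\rangle$, $f^i=\langle v_i,dp\rangle$ for $i=2,3$. Then
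\begin{gather*}
\omega=d(re^1)=dr\,e^1+rf^2e^2+rf^3e^3,\\
d(e^2e^3)=-d(f^2f^3)=e^1\W(f^2e^3+e^2f^3).
\end{gather*}
For functions $A,B$ of $r$, consider
\begin{align*}
\psi_{A,B}&=d(Bf^2f^3-Ae^2e^3)\\
&=B'\,dr\,f^2f^3-A'\,dr\,e^2e^3-(A+B)\,e^1\W(f^2e^3+e^2f^3).
\end{align*}
By \eqref{diag}, this form is positive whenever $A'$, $B'$ and $A+B$ are positive.

The forms $re^2e^3$ and $r^3f^2f^3$ are the contractions of the horizontal and vertical volume forms with $rp$, so they extend smoothly over the zero section. Hence so does $\psi_*=\psi_{r,r^3/3}$. The four coefficients in \eqref{diag} tend to $1$ as $r\to0$. Thus $\psi_*$ is positive on $T^*S^3$, and its pull-back to the zero section vanishes.

The map $z=\sqrt r\,(p+iq)$ is a symplectomorphism onto $\mathcal Q\smallsetminus\{0\}$. The holomorphic volume form $\Omega$ of $\mathcal Q$ is $\SO(4)$-invariant and homogeneous of degree two. Its contraction with the Euler field is therefore a constant multiple of $r(f^2+ie^2)\W(f^3+ie^3)$, and we normalize $\Omega$ to be the differential of this form. Then $\psi_{cr,cr}=c\re\Omega$.

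\smallskip\noindent{\bf 2) A normal form near the spheres.}
Let $\Lambda$ be one of the $L_i$, and identify a neighbourhood of it symplectically with a neighbourhood of the zero section of $T^*S^3$. We claim that $\psi$ can be modified near $\Lambda$ so as to equal $\psi_*$ on a smaller neighbourhood. The argument follows Gromov's local flexibility lemma \cite[2.2.7]{Gro}.

Let $\mathcal K\to\Lambda$ be the bundle of primitive 3-forms on $TM|_\Lambda$ which vanish on $T\Lambda$. A positive element of $\mathcal K$ is determined by a compatible complex structure, a norm, and the orientation induced on $\Lambda$ by $\psim$. The first two data range in a contractible space. After composing our identification with a reflection of $S^3$ if necessary, we can therefore join the values of $\psi$ and $\psi_*$ along $\Lambda$ by a path $k_\tau$, $\tau\in[0,1]$, of positive sections of $\mathcal K$.

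At a point, take coordinates with $T\Lambda=\{y=0\}$. The fibre of $\mathcal K$ is the sum of three irreducible $\mathrm{GL}(3,\R)$-modules, of dimensions $1,6,6$, generated by $dy_1dy_2dy_3$, $dy_1dy_2dx_3$ and $dy_1dx_2dx_3$. These forms lie in the image of $s(dy_1)$, by \eqref{symbol}. So $\mathcal K$ is spanned by the images of $s(\xi)$, with $\xi$ conormal to $\Lambda$. Choosing a right inverse, we associate with each section $k$ of $\mathcal K$ a form $\beta_k$, quadratic in the normal variables, with $D\beta_k=k$ along $\Lambda$. It satisfies
\[
\limsup_{t\to0}\ \sup|D(\chi(r/t)\beta_k)|\leq C_1\sup|k|,
\]
where $C_1$ does not depend on $k$.

Suppose that a closed positive form has the values $k_\tau$ along $\Lambda$. Add $D(\chi(r/t)\beta_k)$ to it, with $k=k_{\tau'}-k_\tau$. The result has the values $k_{\tau'}$ along $\Lambda$. It is positive for small $t$, provided that $|\tau'-\tau|$ is less than a constant depending only on the path and on $C_1$. After finitely many steps we reach $k_1$, and Lemma \ref{cutoff} proves the claim.

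\smallskip\noindent{\bf 3) The transition.}
Now $\psi=\psi_*$ for $r<2r_0$, say. For small $c>0$, choose positive functions $A,B$ with positive derivatives, which equal $r$ and $r^3/3$ respectively for $r\geq r_0$, and both equal $cr$ near $0$. Replace $\psi$ by $\psi_{A,B}$ near each sphere. We get a Type IIA structure on $M^\circ=M\smallsetminus\bigcup L_i$. Both forms extend smoothly to $\widehat M$: near each exceptional curve, $\omega$ is pulled back from $\C^4$, and $\psi$ is the real part of a holomorphic volume form.

Take a class which is positive on the exceptional curves. Represent it by a closed 2-form $\zeta$ which, near each of them, is a positive multiple of the pull-back of the Fubini--Study form of $\C\mathbb P^1$. For small $t>0$, the form $\omega_t=\omega+t\zeta$ is symplectic, and it is K\"ahler on a fixed neighbourhood of the curves. The closed 5-form $\zeta\W\psi$ vanishes there for reasons of type. Since $H^5_c(M^\circ)\cong H_1(M^\circ;\R)=0$, we have $\zeta\W\psi=d\mu$, with $\mu$ compactly supported in $M^\circ$. Let $\nu_t$ be the 2-form defined by $\omega_t\W\nu_t=\mu$, and set $\psi_t=\psi-t\,d\nu_t$. Then $d\psi_t=0$ and
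\[
\omega_t\W\psi_t=t\,\zeta\W\psi-t\,d\mu=0.
\]
On a fixed neighbourhood of the curves, $\psi_t=\psi$ is positive for $\omega_t$. On the compact complement, $\psi_t$ is positive for small $t$, by openness. So $(\omega_t,\psi_t)$ is a Type IIA structure, and Corollary \ref{IIAisSHF} applies.
\end{proof}

\begin{remark}
Consider the quintic $\sum z_j^5=5\lambda\prod z_j$ in $\C\mathbb P^4$, with $\lambda>1$ close to $1$. Endow it with the Fubini--Study form and with $\psi=\im\Omega$, where $\Omega$ is a holomorphic volume form defined over $\R$. Its real locus has a small spherical component near $[1:\cdots:1]$. The diagonal symmetries preserving $\Omega$ move it to 125 disjoint Lagrangian spheres, and $\psi$ vanishes on all of them. Theorem \ref{coniThm} applies to every subcollection satisfying \eqref{good}; compare the examples in \cite{STY}.
\end{remark}

\section{The topology of compact SHF 6-manifolds}
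We can now show that the SHF condition puts no restriction on the fundamental group.

\begin{theorem}\label{mainThm}\
\begin{enumerate}[1)]
\item Every finitely presented group is the fundamental group of a compact SHF 6-manifold $(M,\omega,\psi)$ with $\psi$ exact.
\item Let $\mathcal P\subset\HH^4$ be a compact right-angled hyperbolic polytope with $f_0$ vertices and $f_2$ two-dimensional faces. Then there is a compact simply connected SHF 6-manifold with $b_3=0$ and $b_2=1+f_0+f_2$. These Betti numbers are unbounded.
\end{enumerate}
None of these SHF structures is Calabi--Yau, and the manifolds in 2) are not diffeomorphic to K\"ahler manifolds with $c_1=0$.
\end{theorem}

The orbifolds in the proof, and the local models of their resolutions, are those used by Fine and Panov \cite{FP2} to prove the corresponding statements for symplectic manifolds. We include the topological computations for completeness.

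\begin{proof}
Let $Z=\SO_0(4,1)/\mathrm U(2)$ be the twistor space of the real hyperbolic space $\HH^4$. By \cite{PoRa}, it has an invariant SHF structure $(\omega,\psi)$, whose intrinsic torsion form $\sigma$ is non-zero and satisfies $d\sigma=\frac14|\sigma|^2\psi$. Thus $\psi$ has an invariant primitive. For every cocompact lattice $\Gamma\subset\SO_0(4,1)$, the quotient $X=\Gamma\backslash Z$ is a compact SHF orbifold with exact 3-form. Theorem \ref{resThm} gives a compact SHF manifold $M=\widetilde X$, again with exact 3-form.

Assume that $\Gamma$ is contained in the reflection group of a compact right-angled polytope. The non-trivial isotropy groups of $X$ are then elementary abelian 2-subgroups of $\SU(3)$, so they are conjugate to diagonal groups $\Z_2$ or $\Z_2^2$. Over a $\Z_2$-point, the fibre of $\pi:M\to X$ is a projective line. At a $\Z_2^2$-point, three branches of the singular set meet. The resolution there is invariant under permutations of the coordinates, so it is the symmetric toric one, described in \cite[\S3.1]{FP2}. Its central fibre consists of three lines $l_1,l_2,l_3$ through a point. The nearby fibres over the three branches are homologous to $l_1+l_2$, $l_2+l_3$ and $l_3+l_1$.

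The fibres of $X\to\Gamma\backslash\HH^4$ are quotients of $S^2$ by finite rotation groups, hence spheres. So both this map and $\pi$ are proper, with simply connected polyhedra as fibres. By Smale's Vietoris theorem \cite{Sma}, $\pi_1(M)$ is the fundamental group of the topological space $\Gamma\backslash\HH^4$.

\smallskip\noindent{\bf 1)}
We use the following theorem of Panov and Petrunin (\cite{PaPe}, see also \cite[Thm.~2 and \S2.2]{FP2}). Every finitely presented group is the fundamental group of the space $\Gamma\backslash\HH^4$, for some orientation-preserving subgroup $\Gamma$ of finite index in the reflection group of the right-angled 120-cell. The first assertion follows.

\smallskip\noindent{\bf 2)}
Let $\Gamma$ be the orientation-preserving subgroup of the reflection group of $\mathcal P$. Then $\Gamma\backslash\HH^4$ is the double of $\mathcal P$, a 4-sphere, and $M$ is simply connected. The class $[\omega]$ generates $H^2$ of each fibre of $X\to S^4$. By the Leray spectral sequence, $X$ has the Betti numbers of $S^2\times S^4$.

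A non-trivial element of $\Gamma$ with a fixed point is conjugate either to the central symmetry at a vertex of $\mathcal P$, or to the half-turn about the plane of a two-dimensional face. A central symmetry fixes one twistor fibre, whose image in $X$ is a sphere. A half-turn fixes two lifts of its plane to $Z$, corresponding to the two orientations of the plane. The stabilizer of the plane in $\Gamma$ acts on it through the reflection group of the face, and the elements reversing its orientation exchange the two lifts. So these lifts give a single curve in $X$, whose normalization is the double of the face, again a sphere. We conclude that the normalization $\nu:\Sigma'\to S$ of the singular set is a disjoint union of $f_0+f_2$ spheres.

The only non-zero higher direct image of $\R$ under $\pi$ is $R^2\pi_*\R$. Evaluation on the exceptional lines over the $\Z_2$-points defines a map $R^2\pi_*\R\to\nu_*\R$. It is an isomorphism on stalks, since the three classes $l_i+l_j$ are linearly independent. The Leray spectral sequence of $\pi$ therefore has two rows, $H^*(X)$ and $H^*(\Sigma')$, both concentrated in even degrees. It degenerates, and gives $b_3(M)=0$ and $b_2(M)=1+f_0+f_2$.

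Doubling the 120-cell repeatedly along facets produces right-angled polytopes of arbitrarily large volume. By the Gauss--Bonnet theorem, the volume is proportional to the orbifold Euler characteristic of $\mathcal P$, which is at most $1+f_2/4+f_0/16$. So $b_2(M)$ is unbounded.

\smallskip
Finally, $\int_M\psi\W\psim>0$, so $\psim$ cannot be closed when $\psi$ is exact. A compact simply connected K\"ahler threefold with $c_1=0$ has a holomorphic volume form, and hence $b_3\geq2$.
\end{proof}

\begin{remark}
For the 120-cell itself, we get $b_2=1+600+720=1321$. By Stokes' theorem, none of the manifolds in Theorem \ref{mainThm} contains a compact special Lagrangian submanifold calibrated by $\psi$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BKR} T.~Bridgeland, A.~King, M.~Reid. The McKay correspondence as an equivalence of derived categories. \emph{J. Amer. Math. Soc.} {\bf14} (2001).
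\bibitem{ConTom} D.~Conti, A.~Tomassini. Special symplectic six-manifolds. \emph{Q. J. Math.} {\bf58} (2007).
\bibitem{DeBTom} P.~de Bartolomeis, A.~Tomassini. On the Maslov index of Lagrangian submanifolds of generalized Calabi--Yau manifolds. \emph{Internat. J. Math.} {\bf17} (2006).
\bibitem{Dem} J.-P.~Demailly. \emph{Complex analytic and differential geometry}. Online book, 2012.
\bibitem{Ego} D.~Egorov. New equation on the low dimensional Calabi--Yau metrics. arXiv:1104.5575.
\bibitem{FPPZ} T.~Fei, D.~H.~Phong, S.~Picard, X.~Zhang. Geometric flows for the Type IIA string. \emph{Camb. J. Math.} {\bf9} (2021).
\bibitem{FMOU} M.~Fern\'andez, V.~Manero, A.~Otal, L.~Ugarte. Symplectic half-flat solvmanifolds. \emph{Ann. Global Anal. Geom.} {\bf43} (2013).
\bibitem{FP1} J.~Fine, D.~Panov. Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle. \emph{Geom. Topol.} {\bf14} (2010).
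\bibitem{FP2} J.~Fine, D.~Panov. The diversity of symplectic Calabi--Yau six-manifolds. \emph{J. Topol.} {\bf6} (2013). arXiv:1108.5944.
\bibitem{FLY} J.~Fu, J.~Li, S.-T.~Yau. Balanced metrics on non-K\"ahler Calabi--Yau threefolds. \emph{J. Differential Geom.} {\bf90} (2012).
\bibitem{FWW} J.~Fu, Z.~Wang, D.~Wu. Form-type Calabi--Yau equations. \emph{Math. Res. Lett.} {\bf17} (2010).
\bibitem{GT} D.~Gilbarg, N.~S.~Trudinger. \emph{Elliptic partial differential equations of second order}. 2nd ed., Springer, 1983.
\bibitem{Gro} M.~Gromov. \emph{Partial differential relations}. Springer, 1986.
\bibitem{Hit} N.~Hitchin. Stable forms and special metrics. \emph{Contemp. Math.} {\bf288} (2001).
\bibitem{Nash} J.~Nash. $C^1$ isometric imbeddings. \emph{Ann. of Math.} {\bf60} (1954).
\bibitem{PaPe} D.~Panov, A.~Petrunin. Telescopic actions. \emph{Geom. Funct. Anal.} {\bf22} (2012).
\bibitem{PoRa} F.~Podest\`a, A.~Raffero. Homogeneous symplectic half-flat 6-manifolds. arXiv:1711.10346.
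\bibitem{Ric} R.~Richberg. Stetige streng pseudokonvexe Funktionen. \emph{Math. Ann.} {\bf175} (1968).
\bibitem{Sma} S.~Smale. A Vietoris mapping theorem for homotopy. \emph{Proc. Amer. Math. Soc.} {\bf8} (1957).
\bibitem{STY} I.~Smith, R.~P.~Thomas, S.-T.~Yau. Symplectic conifold transitions. \emph{J. Differential Geom.} {\bf62} (2002).
\bibitem{Ste} J.~H.~M.~Steenbrink. Mixed Hodge structure on the vanishing cohomology. In \emph{Real and complex singularities (Oslo, 1976)}, Sijthoff and Noordhoff, 1977.
\bibitem{TomVez} A.~Tomassini, L.~Vezzoni. On symplectic half-flat manifolds. \emph{Manuscripta Math.} {\bf125} (2008).
\bibitem{TsYau} L.-S.~Tseng, S.-T.~Yau. Cohomology and Hodge theory on symplectic manifolds: II. \emph{J. Differential Geom.} {\bf91} (2012).
\bibitem{Xu} F.~Xu. SU(3)-structures and special Lagrangian geometries. arXiv:math/0610532.
\end{thebibliography}

\end{document}
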